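\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\av}[2]{\langle #1\rangle_{#2}}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\al}{\alpha}
\newcommand{\ka}{\kappa}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\lea}{\lessapprox}
\newcommand{\gea}{\gtrapprox}

\begin{document}
\title{On the $A_2$ condition on lines and Stein's problem\\ for the disc multiplier}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction and history of the problem}

By the theorem of Hunt, Muckenhoupt and Wheeden \cite{HMW}, the partial sums of one-dimensional Fourier series are uniformly bounded in $L^2(w)$ exactly when $w\in A_2$. This theorem has two natural continuations in several variables. One leads to Calder\'on--Zygmund operators. There even the dependence on the weight is known: P\'erez, Treil and Volberg \cite{PTV} found it up to a logarithm, and Hyt\"onen \cite{Hy} removed the logarithm.

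The other continuation keeps the original question and asks about circular partial sums, that is, about the disc multiplier. A necessary condition comes from the argument used by C.~Fefferman in \cite{F1}. Large discs approximate half-planes, so the weight must satisfy the $A_2$ condition uniformly on lines of all directions. How far is this condition from being sufficient?

The question has a well known two-weight form. C\'ordoba and Fefferman \cite{CF} proved for singular integrals that
\[
\int |Tf|^2w\le C_s\int |f|^2(Mw^s)^{1/s},\qquad s>1.
\]
Their purpose, as explained in \cite{Co2}, was to find a mechanism that would reduce Bochner--Riesz multipliers to Kakeya maximal functions. Stein \cite{St} asked for such control of the disc and Bochner--Riesz multipliers by maximal functions over thin rectangles.

For radial weights there is a satisfactory theory, see Carbery--Romera--Soria \cite{CRS} and Duoandikoetxea--Moyua--Oruetxebarria--Seijo \cite{DMOS}. For general planar weights Carbery \cite{Ca} and Carbery--Seeger \cite{CS} constructed controlling operators which are bounded on $L^2$, but which are not Kakeya maximal operators. In the closely related Mizohata--Takeuchi problem for the circle, Carbery, Iliopoulou and Wang \cite{CIW} obtained the conjectured inequality at scale $R$ with a loss of $R^{1/3+\e}$. Cairo \cite{Cai} then showed that some loss is unavoidable. Cairo, Gottlieb Fenves, Kova\v{c}, Oliveira, Zakharov and Zhang \cite{CFK} have shown that it is at least a power of $R$. Thus Stein's conjecture for the extension operator, in its usual form, fails by a power.

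We prove that in the plane the power loss disappears if one keeps the exponent $s>1$ and applies the Nikodym maximal operator a fixed number of times. Only a power of the logarithm remains. We also prove that the $A_2$ condition on lines is sufficient up to a power of the logarithm, with no further assumption on the weight. We do not remove these logarithms.

\section{Main results}

Write $\av{w}{P}=|P|^{-1}\int_Pw$. For $1\le R\le\infty$ put
\[
[w]_R:=\sup_P\av{w}{P}\av{w^{-1}}{P},\qquad N_Rg(z):=\sup_{P\ni z}\av{|g|}{P}.
\]
Here $P$ runs over the rectangles in $\R^2$, of all sizes and orientations, whose ratio of sides is at most $R$. Thus $N_R$ is the Nikodym maximal operator; $N_R^k$ denotes its $k$-th iterate. By Fubini's and Lebesgue's theorems, $[w]_\infty<\infty$ if and only if $w$ satisfies the one-dimensional $A_2$ condition, with a uniform constant, on almost every line of each direction.

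For $0<\delta\le1/16$ we denote by $B_\delta$ any operator of the form
\[
\widehat{B_\delta f}(\zeta)=h\Bigl(\frac{|\zeta|^2-1}{\delta}\Bigr)\hat f(\zeta),\qquad \operatorname{supp}h\subset[-1,1],\quad \|h\|_{C^{20}}\le1 .
\]
For a $\mathbb Z^2$-periodic function let $S_Rf(z)=\sum_{|n|\le R}\hat f(n)e^{2\pi in\cdot z}$.

\begin{thm}\label{one}
Let $[w]_\infty<\infty$. There are $A$ and $C$, depending only on $[w]_\infty$, such that
\[
\|B_\delta\|_{L^2(w)\to L^2(w)}\le C\Bigl(\log\frac1\delta\Bigr)^{A}.
\]
If $w$ is also $\mathbb Z^2$-periodic, then $\|S_R\|_{L^2(\mathbb T^2,w)\to L^2(\mathbb T^2,w)}\le C(\log R)^{A+1}$ for $R\ge4$.
\end{thm}

\begin{thm}\label{stein}
For every $s>1$ there are $k$, $A$ and $C$ such that for all measurable $w\ge0$ and all $f\in L^2(\R^2)$
\[
\int|B_\delta f|^2w\le C\Bigl(\log\frac1\delta\Bigr)^{A}\int|f|^2\bigl(N_{1/\delta}^k(w^s)\bigr)^{1/s}.
\]
\end{thm}

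\noindent{\bf Remarks.} 1. Summing Theorem \ref{one} over dyadic $\delta$ shows that a logarithmic smoothing of the disc suffices. If $[w]_\infty<\infty$ and $\beta>A+1$, then the multiplier $\bigl(\log\frac{e}{1-|\zeta|^2}\bigr)^{-\beta}\one_{\{|\zeta|<1\}}$ and all its dilates are uniformly bounded on $L^2(w)$.

\noindent 2. The number $k$ in Theorem \ref{stein} does not depend on $\delta$, and $s$ may be arbitrarily close to $1$.

\medskip
Both theorems follow from an estimate between two sets.

\begin{thm}\label{sets}
For every $\e>0$ there is $C_\e$ with the following property. If $\La\ge2$, $w\ge\La$ on a set $E$, and $w\le1$ on a set $F$, then
\[
\|\one_EB_\delta\one_F\|_{L^2\to L^2}\le C_\e\Bigl([w]_{1/\delta}\log\frac1\delta\Bigr)^{C_\e}\La^{-\frac12+\e}.
\]
\end{thm}

The loss here is a small power of $\La$, not of $1/\delta$. Such a loss is absorbed by the reverse H\"older inequality, or by the exponent $s$.

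Sections \ref{packets}--\ref{setsproof} contain the proof of Theorem \ref{sets}. We suppose that a wave can send more of its energy into the region of large weight than a beam of particles could. We take the worst such wave and record the scales at which the weight gains successive equal factors. Then we prove three inequalities for the gaps between these scales and show that they are incompatible. Theorems \ref{one} and \ref{stein} are deduced in Section \ref{mainproofs}.

The analytic tools are Fefferman's biorthogonality \cite{F2} and C\'ordoba's $L^2$ argument for tubes \cite{Co1}. Passing to an extremal configuration and selecting a densest convex set are devices taken from work on the Kakeya problem, see \cite{WZ,GWZ}. The splitting of $|f|^2$ into a square function and an oscillating part is in the spirit of the high--low method of \cite{GMW}.

\section{The proof of Theorem \ref{sets} begins. Wave packets}\label{packets}

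Write $z=(x,y)$ and $\zeta=(\xi,\eta)$. The signs $\lesssim$ and $\sim$ hide constants. A \emph{plank} is a set $\{y\in I,\ x+vy\in J\}$, where $I,J$ are intervals. It has \emph{height} $|I|$, \emph{width} $|J|$ and \emph{slope} $v$. By $KP$ we denote the concentric dilate of $P$. We often use the following elementary fact.

\begin{itemize}
\item[(G)] Let planks $P,P'$ have widths $b\lesssim b'$, heights $h\lesssim h'$, and slopes with $|v-v'|h\lesssim b'$. If $K\ge1$ and $KP$ meets $KP'$, then $KP\subset CKP'$.
\end{itemize}

A plank with $(\operatorname{diam}P)^2\le KR|P|$, $K\ge1$, lies in a rectangle of area $\lesssim K|P|$ with ratio of sides at most $R$. Hence, for such $P$ and for $X\subset P$,
\begin{equation}\label{doubling}
\av{w}{P}\av{w^{-1}}{P}\lesssim K^2[w]_R,\qquad w(P)\lesssim K^2[w]_R\,\frac{|P|^2}{|X|^2}\,w(X).
\end{equation}

Fix real functions $\gamma,\psi,\chi$ on $\R$, all of Gevrey class $2$, such that:
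\begin{itemize}
\item $\gamma''\sim1$, and $\gamma(\xi)=-\sqrt{1-\xi^2}$ for $|\xi|\le3/4$;
\item $\operatorname{supp}\psi\subset[-1,1]$ and $\sum_{n\in\mathbb Z}\psi(\cdot-n)^2=1$;
\item $\one_{[-1,1]}\le\chi\le\one_{[-4,4]}$.
\end{itemize}
Let $c\ge0$ be an integer. The \emph{directions of level $c$} are the points $\al\in2^{-c}\mathbb Z$ with $|\al|\le1+8\cdot2^{-c}$. The function
\[
m_{c,\al}(\zeta)=\psi\bigl(2^c(\xi-\al)\bigr)\,\chi\bigl(4^c(\eta-\gamma(\xi))\bigr)
\]
is supported in the parallelogram
\[
|\xi-\al|\le\frac{2^{-c}}{2\sigma},\qquad|\eta-\gamma(\al)-\gamma'(\al)(\xi-\al)|\le\frac{4^{-c}}{2\sigma},
\]
where $\sigma$ is a small absolute constant. A \emph{tile} $T$ of level $c$ and direction $\al_T=\al$ is a plank of slope $\gamma'(\al)$ for which $\sigma^{-1}I$ and $\sigma^{-1}J$ are dyadic intervals of lengths $4^c$ and $2^c$. With $z_T$ the center of $T$, define
\[
\hat\f_T(\zeta)=|T|^{1/2}m_{c,\al}(\zeta)e^{-2\pi iz_T\cdot\zeta}.
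\]
In affine coordinates adapted to its parallelogram, $m_{c,\al}$ obeys uniform Gevrey bounds. Therefore
\begin{equation}\label{decay}
|\f_T|\lesssim|T|^{-1/2}\omega_T,\qquad \omega_T(z):=\exp\bigl(-C^{-1}\inf\{K\ge1:z\in KT\}^{1/2}\bigr).
\end{equation}

Let $\Phi_cf=(\langle f,\f_T\rangle)_T$, where $T$ runs over the tiles of level $c$. Expanding in Fourier series on each parallelogram, we see that $\Phi_c^*\Phi_c$ is the multiplier $\sum_\al m_{c,\al}^2$. This function is at most $1$, and it equals $1$ on the spectrum of every packet of level greater than $c$. Put $U_{c',c}=\Phi_{c'}\Phi_c^*$ for $c'<c$, and $U_{c,c}=\mathrm{Id}$. These operators are contractions, and
\begin{equation}\label{semigroup}
U_{c'',c'}U_{c',c}=U_{c'',c},\qquad\Phi_{c'}^*U_{c',c}=\Phi_c^*\qquad(c''\le c'\le c).
\end{equation}

Most of the paper is devoted to the following statement.

\begin{thm}\label{tiles}
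Let $0\le c'<c$, $4^c\le R\le2^L$, $2\le\La\le2^L$, and $Q=[w]_R$. Let $\mathcal A$ be the set of tiles of level $c$ with $\av{w}{T}\le1$, and $\mathcal B$ the set of tiles of level $c'$ with $\av{w}{t}\ge\La$. Then for every $\e>0$
\[
\Gamma:=\|\one_{\mathcal B}U_{c',c}\one_{\mathcal A}\|^2\le C_\e(QL)^{C_\e}\La^{-1+\e}.
\]
\end{thm}

\section{The proof of Theorem \ref{tiles}. An extremal chain}

Call a sequence of data $(w,R,L,\La,c',c)$ \emph{admissible} if $\La\to\infty$ and $QL=\La^{o(1)}$. Along such a sequence, $X\lea Y$ means $X\le\La^{o(1)}Y$, and $X\approx Y$ means $X\lea Y\lea X$. Let $\ka$ be the supremum of $\limsup\log(\La\Gamma)/\log\La$ over all admissible sequences. Since $\Gamma\le1$, we have $\ka\le1$.

Suppose that the theorem fails for some $\e$. Then for each $n$ there are data with $\La\ge\La\Gamma\ge n(QL)^n\La^\e$. They form an admissible sequence, so
\[
0<\ka\le1.
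\]
Every admissible sequence satisfies $\Gamma\lea\La^{\ka-1}$. A diagonal argument gives one with $\Gamma\approx\La^{\ka-1}$. We fix it, pass to subsequences freely, and look for a contradiction. We also fix an integer $p>4/\ka$ and a large integer $k$. The latter depends only on $\ka$ and $p$ and is chosen in Section \ref{end}. Constants may depend on $k$.

Put $D=L^3$, so that $D\to\infty$ and $D\lea1$. A quantity is \emph{negligible} if it is $O(2^{-ML})$ for every $M$. By \eqref{decay}, $\f_T$ is negligible outside $DT$. Every plank on which we use the $A_2$ condition has bounded slope, and its width and height are $\gtrsim1$ and $\lea R$. So the factor $K^2[w]_R$ in \eqref{doubling} is always $\lea1$.

\subsection{The choice of levels}

Let $\la=\La^{1/(k+2)}$ and divide $w$ by $\la$. Now $\av{w}{T}\le\la^{-1}$ on $\mathcal A$ and $\av{w}{t}\ge\la^{k+1}$ on $\mathcal B$. Let $\Pi_d$ be the restriction to the tiles of level $d$ with average at most $1$. Telescoping the operators $U_{c',d}\Pi_dU_{d,c}$ gives
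\[
\one_{\mathcal B}U_{c',c}\one_{\mathcal A}=\sum_{d=c'+1}^{c}\one_{\mathcal B}U_{c',d-1}\bigl(\Pi_{d-1}^\perp U_{d-1,d}\Pi_d-\Pi_{d-1}U_{d-1,d}\Pi_d^\perp\bigr)U_{d,c}\one_{\mathcal A}.
\]
Up to an operator of negligible norm, $U_{d-1,d}$ connects only tiles with neighboring directions whose $D$-dilates meet. By (G) and \eqref{doubling}, the ratio of the averages over two such tiles is $\approx1$. In each term above one of these averages is at most $1$ and the other exceeds $1$. So we may restrict both levels to tiles with average $\approx1$. We keep the largest of the $O(L)$ terms and put $c_0=d-1$.

Repeat this with the factor $U_{c',c_0}$ and the threshold $\la$, and continue with the thresholds $\la^2,\dots,\la^k$. We obtain levels $c=c_{-1}>c_0>\dots>c_k$ and contractions
\[
V_j=\one_{Z_j}U_{c_j,c_j+1}\one_{Z_j'}U_{c_j+1,c_{j-1}},\qquad0\le j\le k,
\]
where all tiles in $Z_j$ and $Z_j'$ have average $\approx\la^j$, such that
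\[
\|\one_{\mathcal B}U_{c',c_k}V_k\cdots V_0\one_{\mathcal A}\|^2\gea\la^{(k+2)(\ka-1)}.
\]
Necessarily $c_j+1<c_{j-1}$ and $c'<c_k$, since otherwise the product vanishes. Each of the $k+2$ factors, restricted to the tiles on which it acts, has squared norm $\lea\la^{\ka-1}$ by the definition of $\ka$. Hence
\begin{equation}\label{links}
\|V_j\one_{Z_{j-1}}\|^2\lea\la^{\ka-1}\quad(1\le j\le k),\qquad\|V_k\cdots V_1\one_{Z_0}\|^2\gea\la^{k(\ka-1)}.
\end{equation}

For $t\in Z_j$ we can write
\begin{equation}\label{formula}
(V_ja)(t)=\Bigl\langle\sum_Ta(T)\f_T,\ \tilde\f_t\Bigr\rangle,\qquad\tilde\f_t=\sum_{t'\in Z_j'}\langle\f_t,\f_{t'}\rangle\f_{t'}.
\end{equation}
The functions $\tilde\f_t$ satisfy Bessel's inequality and a bound of the form \eqref{decay}. Their spectrum lies in $\{|\xi-\al_t|\le2\cdot2^{-c_j}\}$.

\subsection{Bookkeeping}

We now choose finite families $\TT_j\subset Z_j$, called \emph{generations}, a vector $a_0$ supported on $\TT_0$, and the vectors $a_j=\one_{\TT_j}V_ja_{j-1}$. We need three definitions.

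\medskip
\noindent{\bf Definitions.} Let $t\in Z_j$, $j\ge1$.

\noindent1. A \emph{parent} of $t$ is a tile $T\in\TT_{j-1}$ with $|\al_T-\al_t|\le3\cdot2^{-c_j}$ and $t\subset D^2T$. By (G), only parents contribute to $(V_ja_{j-1})(t)$, up to a negligible error. Iterating the relation gives \emph{ancestors} and \emph{descendants}. An ancestor $T$ of $t$ satisfies $|\al_T-\al_t|\le6\cdot2^{-c_j}$ and $t\subset CD^2T$.

\noindent2. For $0\le i<j$, the \emph{cell} $W_i(t)$ is obtained from $t$ by replacing the interval $J$ with its dyadic ancestor of length $\sigma2^{c_i}$. It has the height and direction of $t$ and the width of generation $i$. The tiles of level $c_j$ and direction $\al_t$ that partition it are called \emph{its tiles}.

\noindent3. We call $t$ \emph{thin} if $\av{w}{W_{j-1}(t)}\le\la^{j-\ka/2}$.

\medskip
Up to a negligible error, $V_k\cdots V_1$ moves supports by at most $2^{CL}$. So the lower bound in \eqref{links} is attained, up to a constant, on a unit vector supported on at most $2^{CL}$ tiles.

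Start from this vector and proceed inductively in $j$. At step $j\ge1$ take $V_ja_{j-1}$ and discard the tiles without parents. At most $2^{CL}$ tiles remain. At every step discard the coefficients smaller than $2^{-C'L}$, with $C'$ large. Split the remaining tiles into $L^{O(1)}$ classes according to the dyadic sizes of the quantities below, whenever these are defined. Let $\TT_j$ be the class that gives the largest contribution after $V_k\cdots V_{j+1}$ is applied. Thus there are numbers $g_j,n_j,h_{ij},\pi_{ij},n_j^+,b_j$ such that for every $t\in\TT_j$:
\begin{itemize}
\item $|a_j(t)|^2/|t|\sim g_j$, and $t$ has $\sim n_j$ parents;
\item $\av{w}{W_i(t)}\sim h_{ij}$ for each $i<j$;
\item the thin tiles of $Z_j$ form a fraction $\sim\pi_{ij}$ of the tiles of $W_i(t)$;
\item $\#\{T\in\TT_{j-2}:|\al_T-\al_t|\le6\cdot2^{-c_j},\ t\subset D^3T\}\sim n_j^+$;
\item $\#\{T\in\TT_{j-2}:Dt\subset D^4T\}\sim b_j$.
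\end{itemize}
Each quantity depends only on $w$ and on earlier choices, so the selection is not circular. By \eqref{links},
\begin{equation}\label{mass}
m_j:=\|a_j\|^2\sim g_j\sum_{t\in\TT_j}|t|\approx\la^{j(\ka-1)}.
\end{equation}
Since $g_j\ge2^{-CL}$ and $\#\TT_j\le2^{CL}$, negligible errors are absorbed in all the estimates below. We omit them.

We record one counting fact. A tile $u\in\TT_l$ is joined to $\TT_i$ by $\sim n_{i+1}\cdots n_l$ chains of parents. If the direction of the end of the chain in $\TT_i$ is fixed, each tile of the chain has $O(1)$ possible directions and $\lea1$ possible positions. Therefore
\begin{equation}\label{count}
u\ \text{has}\ \approx n_{i+1}\cdots n_l\ \text{ancestors in}\ \TT_i,\ \text{with}\ \approx n_{i+1}\cdots n_l\ \text{different directions}.
\end{equation}

\section{Concentration in one generation}

Call a pair $T,T'\in\TT_j$ \emph{far} if $|\al_T-\al_{T'}|>3\cdot2^{-c_j}$. If $f$ is a sum of terms $a_j(T)\f_T$ over a subfamily of $\TT_j$, then
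\begin{equation}\label{highlow}
|f|^2\le Cg_j\sum_T\omega_T+\sum_{(T,T')\ \text{far}}a_j(T)\overline{a_j(T')}\,\f_T\overline{\f_{T'}},
\end{equation}
where both sums run over the subfamily.

\begin{lm}\label{biorth}
Let $H$ be the sum of $a_j(T)\overline{a_j(T')}\f_T\overline{\f_{T'}}$ over any collection $\mathcal G$ of far pairs, each pair being repeated $O(1)$ times. Then
\[
\|H\|_2^2\lesssim g_j^2\sum_{\mathcal G}|DT\cap DT'|.
\]
\end{lm}

\begin{proof}
This is Fefferman's argument. A point in the spectrum of $\f_T\overline{\f_{T'}}$ has the form
\[
\bigl(q,\ \gamma(\xi'+q)-\gamma(\xi')+O(4^{-c_j})\bigr),
\]
where $\xi'$ and $\xi'+q$ are within $2^{-c_j}$ of $\al_{T'}$ and $\al_T$ respectively. In particular $|q|\ge2^{-c_j}$. The derivative of $\gamma(\xi'+q)-\gamma(\xi')$ in $\xi'$ has size $\sim|q|$. So the point determines $(\al_T,\al_{T'})$ up to $O(1)$ choices. By Plancherel's theorem it suffices to treat one pair of directions. There we use \eqref{decay}, the Cauchy--Schwarz inequality, and the bound $\sum\omega_T\lesssim1$ for tiles of one direction.
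\end{proof}

The number
\[
K_j:=\frac{g_j}{n_jg_{j-1}}
\]
compares the energy density on a tile with the sum of the densities on its parents. It measures constructive interference.

\begin{lm}\label{conc}
For $1\le j\le k$ we have $\la^\ka\lea K_j\lea\min(n_j,\la)$.
\end{lm}

\begin{proof}
By \eqref{formula} and \eqref{decay}, $g_j\lesssim n_j^2g_{j-1}$. That is, $K_j\lesssim n_j$.

The tiles $t\in\TT_j$ having a given parent $T$ lie in $D^2T$ and have $O(1)$ directions, so their overlap is bounded. Hence $\la^j\sum|t|\lea w(D^2T)\lea\la^{j-1}|T|$. Summing over $T$ gives $m_j\lea K_jm_{j-1}/\la$. By \eqref{mass}, $K_j\gea\la^\ka$.

It remains to prove $K_j\lea\la$. Fix a direction $\al$ of level $c_j$. Let $X_\al$ be the union of $Dt$ over the tiles $t\in\TT_j$ with $\al_t=\al$. Let $f_\al$ be the sum of $a_{j-1}(T)\f_T$ over $|\al_T-\al|\le3\cdot2^{-c_j}$. In \eqref{highlow} for $f_\al$, keep only the far pairs with $DT\cap DT'\cap X_\al\ne\emptyset$, and call their sum $H_\al$. The other far pairs are negligible on $X_\al$. For $t\in\TT_j$ with $\al_t=\al$ we get
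\[
g_j|t|\lea\int_{Dt}|f_\al|^2\lea n_jg_{j-1}|t|+\int_{Dt}|H_\al|.
\]
The first term on the right is absorbed because $K_j\gea\la^\ka$. Squaring and summing, we find $g_jm_j\lea\sum_\al\|H_\al\|_2^2$.

Fix $T$ and a dyadic number $\phi$, and consider the retained pairs $(T,T')$ with $|\al_T-\al_{T'}|\sim\phi$. Cut $DT$ by horizontal lines into pieces of height $\sim2^{c_{j-1}}/\phi$. Suppose that a piece meets some $Dt\subset X_\al$. If $DT'$ meets this piece, then $CDT'$ contains it, and by (G) $T'$ is a parent of $t$. So there are $\lesssim n_j$ such $T'$. For each of them $|DT\cap DT'|$ is $\lea$ the area of the piece. Summing over the pieces and over the $O(L)$ values of $\phi$, we get $\sum_{T'}|DT\cap DT'|\lea n_j|T|$.

By Lemma \ref{biorth}, $g_jm_j\lea g_{j-1}n_jm_{j-1}$. Thus $K_j\lea m_{j-1}/m_j\lea\la$.
\end{proof}

Passing to a subsequence, we may assume that $\log K_j/\log\la\to\nu_j\in[\ka,1]$. Put
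\[
\nu(i,j):=\nu_{i+1}+\dots+\nu_j.
\]
We may also assume that the order relations among the finitely many differences $c_i-c_j$ do not change along the sequence.

\section{The weight of cells}

\subsection{Cells are light}

Fix $i<j$. Let $W$ run over the distinct cells $W_i(t)$, $t\in\TT_j$. Let $\mathcal R(W)\subset\TT_i$ consist of the ancestors of those tiles of $W$ that belong to $\TT_j$. Put
\[
\Sigma_{ij}:=g_i\sum_W|W|\,\#\mathcal R(W).
\]
The cells with a given $T\in\mathcal R(W)$ have $O(1)$ directions, and by (G) they lie in $CD^2T$. So the sum of $h_{ij}|W|$ over them is $\lea\la^i|T|$. Therefore
\begin{equation}\label{sigma}
\Sigma_{ij}\lea\frac{m_i\la^i}{h_{ij}}.
\end{equation}

\begin{lm}\label{light}
We have $h_{ij}\lea\la^{j-\ka(j-i)}$. In particular, far enough along the sequence, all tiles of $\TT_j$ are thin for $j\ge1$.
\end{lm}

\begin{proof}
By \eqref{mass} and \eqref{sigma} it suffices to show that $m_j\lea\Sigma_{ij}$. This is a local conservation of energy.

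For a vector $a$ on tiles of one level let
\[
\|a\|_*^2=\sup_I\frac1{|I|}\sum_{T:\,I_T=I}|a(T)|^2,
\]
where $I_T$ is the projection of $T$ to the $y$-axis. If $f=\sum a(T)\f_T$, then $\int|f(x,y)|^2dx\lesssim\|a\|_*^2$ for every $y$. Indeed, different directions have boundedly overlapping spectra in $\xi$, and for one direction the bound follows from \eqref{decay}. Apply Bessel's inequality for the functions $\tilde\f_t$ with $I_t=I$ to $f\one_{\R\times DI}$. We obtain $\|\one_{\TT_r}V_ra\|_*\lea\|a\|_*$ for each $r$.

When we compute $a_j$ on the tiles of $W$, we may replace $a_i$ by its restriction $a$ to $\mathcal R(W)$. Clearly $\|a\|_*^2\lesssim g_i2^{c_i}\#\mathcal R(W)$. So the sum of $|a_j(t)|^2$ over the tiles of $W$ is $\lea4^{c_j}\|a\|_*^2\lesssim g_i|W|\#\mathcal R(W)$. Now sum over $W$.
\end{proof}

\subsection{How heavy cells arise}

\begin{lm}\label{heavy}
Let $\FF$ be a finite family of tiles from $Z_j$, repetitions allowed, contained in a plank $P$. Suppose that
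\[
\sum_{t,t'\in\FF}|t\cap t'|\lea\Delta\sum_{t\in\FF}|t|,\qquad\text{and put}\quad\beta=\frac1{\Delta|P|}\sum_{t\in\FF}|t|.
\]
Then $\av{w}{P}\gea\beta\la^j$. If $i<j$ and the width of $P$ is at least $2^{c_i}$, then also $\av{w}{W_i(t)}\gea\beta\la^j$ for some $t\in\FF$.
\end{lm}

\begin{proof}
By \eqref{doubling} and Chebyshev's inequality for $w^{-1}$, there is $\tau\approx\la^j$ such that $Y=P\cap\{w\ge\tau\}$ contains at least half of each $t\in\FF$. Let $\rho=\one_Y\sum_\FF\one_t$, so that $\int\rho\ge\frac12\sum|t|$. The hypothesis bounds $\|\rho\|_2$. By the Cauchy--Schwarz inequality there is $\beta'\approx\beta$ such that for every set $X$
\[
\int_X\rho\le\Bigl(\frac{|X|}{\beta'|P|}\Bigr)^{1/2}\int\rho .
\]
Taking $X=Y$ gives $|Y|\ge\beta'|P|$, which proves the first claim.

Cut $P$ into horizontal segments of length between $2^{c_i}$ and $2^{c_i+1}$. Call a segment dense if $Y$ occupies at least the fraction $\beta'/4$ of it. The part of $Y$ in the other segments has measure at most $\beta'|P|/4$, so it carries at most half of $\int\rho$. Hence some $t\in\FF$ has a quarter of its area in dense segments. The dense segments meeting $t$ lie in $CW_i(t)$ and occur at a quarter of the heights in $I_t$ at least. So $w(CW_i(t))\gtrsim\tau\beta'|W_i(t)|$, and \eqref{doubling} finishes the proof.
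\end{proof}

\section{Three estimates of the gaps}

\subsection{Later gaps are not too long}

Tiles can interfere only where they cross. If they cross often at a large angle, then their cells are heavy.

\begin{lm}\label{gapA}
If $m\ge1$, $j\ge pm$ and $j+m<k$, then $c_j-c_{j+m}<c_{j-pm}-c_j$.
\end{lm}

\begin{proof}
Put $i=j-pm$, $l=j+m+1$, $\beta=\la^{-2(m+1)}$, and suppose that $c_j-c_{j+m}\ge c_i-c_j$. By \eqref{count}, \eqref{mass} and Lemma \ref{conc},
\[
\sum_{T\in\TT_j}\ \sum_{\substack{u\in\TT_l\\ \text{descendant of }T}}|u|\approx\frac{n_{j+1}\cdots n_l\,m_l}{g_l}=\frac{m_l}{g_jK_{j+1}\cdots K_l}\gea\beta\sum_{T\in\TT_j}|T|.
\]
Fix $T$ whose descendants in $\TT_l$ have total area $\gea\beta|T|$.

Each such descendant $u$ has parents in $\gea\la^\ka$ different directions. One of these is at distance at least $7\cdot2^{-c_{j+m}}$ from $\al_T$. So $u$ has an ancestor $T(u)\in\TT_j$ with $|\al_{T(u)}-\al_T|\ge2^{-c_{j+m}}$. Losing a factor $O(L)$, we keep only those $u$ for which this distance is $\sim\phi$, for one dyadic $\phi\ge2^{-c_{j+m}}$.

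The remaining $u$ have bounded overlap and lie in $CD^2T$. So their projections to the $y$-axis cover a set of measure $\gea\beta4^{c_j}$. Take a maximal $2^{c_j}/\phi$-separated subset $y_1<\dots<y_n$ of this set. Then $n\gea\beta\phi2^{c_j}$. Let $T_r=T(u)$ for a tile $u$ containing a point at height $y_r$.

At height $y_r$, the axis of $T_r$ is within $CD^22^{c_j}$ of the axis of $T$. If $|r-s|\ge D^3$, then at the same height the axis of $T_s$ is at distance $\gtrsim|r-s|2^{c_j}$ from both. If $T_r$ and $T_s$ nevertheless meet, their slopes differ by $\gea|r-s|2^{-c_j}$. Then $|T_r\cap T_s|\lea|T|/|r-s|$. Consequently
\[
\sum_{r,s}|T_r\cap T_s|\lea\sum_r|T_r|.
\]
All the $T_r$ lie in a plank parallel to $T$, of height $CD^24^{c_j}$ and of width $CD^2\phi4^{c_j}\ge2^{c_i}$. Their total area is $\gea\beta$ times its area. Lemma \ref{heavy} gives $h_{ij}\gea\beta\la^j\ge\la^{j-4m}$. But Lemma \ref{light} gives $h_{ij}\lea\la^{j-\ka pm}$, and $\ka p>4$.
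\end{proof}

\subsection{Later gaps are not too short}

Many waves traveling in different directions cannot all concentrate on the same set.

\begin{lm}\label{gapB}
If $j\ge1$ and $j+p+1\le k$, then $c_{j-1}-c_j<c_j-c_{j+p+1}$.
\end{lm}

\begin{proof}
We write the proof for $j=1$. The general case follows by shifting the indices and dividing $w$ by $\la^{j-1}$. Suppose that
\begin{equation}\label{flat}
4^{c_1}2^{-c_{p+2}}\le2^{c_0}.
\end{equation}

First we claim that
\begin{equation}\label{background}
b_2\gea\la^{\ka p}n_2^+.
\end{equation}
Take $u\in\TT_{p+2}$ and an ancestor $t\in\TT_2$ of $u$. By \eqref{count} and Lemma \ref{conc}, $u$ has $\gea\la^{\ka p}$ ancestors $t'\in\TT_2$ with $13\cdot2^{-c_2}$-separated directions. For each $t'$ consider the $\sim n_2^+$ tiles $T\in\TT_0$ counted in the definition of $n_2^+$. These families are disjoint. Each such $T$ has $u\subset CD^3T$ and $|\al_T-\al_t|\lesssim2^{-c_{p+2}}$. Since $u\subset CD^2t$, \eqref{flat} and (G) give $Dt\subset D^4T$. This proves \eqref{background}.

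For a direction $\al$ of level $c_2$, let $\TT^\al\subset\TT_1$ be the set of parents of the tiles $t\in\TT_2$ with $\al_t=\al$. Next we claim that
\begin{equation}\label{overlap}
\sum_{S\in\TT^\al}\one_{DS}\lea n_2^+/n_1.
\end{equation}
Let $z\in DS$, where $S$ is a parent of $t$ and $\al_t=\al$. Suppose also that $z\in DS'$ with $S'\in\TT^\al$, and let $T$ be a parent of $S'$. Then $|\al_T-\al|\le6\cdot2^{-c_2}$ and $z\in CD^2T$. By \eqref{flat} and (G), $t\subset D^2S\subset D^3T$. So $T$ is one of the $\sim n_2^+$ tiles counted for $t$. Each $S'$ has $\sim n_1$ parents, and each $T$ is a parent of $\lea1$ tiles $S'$ with $z\in DS'$. This proves \eqref{overlap}.

Put
\[
f_\al=\sum_{S\in\TT^\al}a_1(S)\f_S,\qquad X=\bigcup_{t\in\TT_2}Dt,\qquad v=\min(\la^{-2}w,1).
\]
For $t\in\TT_2$ we have $\av{v^{-1}}{Dt}\lea1$ by \eqref{doubling}. So \eqref{formula} and the Cauchy--Schwarz inequality give $|a_2(t)|^2\lea\int_{Dt}|f_{\al_t}|^2v$. Sum over $t$ and use \eqref{highlow}:
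\[
m_2\lea\int_Xv\sum_\al|f_\al|^2\lesssim g_1\sum_{S\in\TT_1}\int\omega_Sv+\|H\|_2|X|^{1/2}.
\]
Here $H$ collects the far pairs from all the families $\TT^\al$, and each pair occurs $O(1)$ times. The first term is $\lea m_1/\la$. By Lemma \ref{biorth} and \eqref{overlap},
\[
\|H\|_2^2\lea g_1m_1n_2^+/n_1=K_1g_0n_2^+m_1.
\]
On $X$ we have $\sum_{T\in\TT_0}\one_{D^4T}\gtrsim b_2$, so $|X|\lea m_0/(g_0b_2)$. Now use \eqref{background} together with $K_1\lea\la$, $m_0\lea\la m_1$ and $\ka p>4$:
\[
\|H\|_2^2\,|X|\lea K_1m_0m_1\la^{-\ka p}\lea m_1^2\la^{-2}.
\]
Thus $m_2\lea m_1/\la$, which contradicts \eqref{mass}.
\end{proof}

\subsection{The concentration must decay}

This is the central step. Interference at late generations requires many directions. Each of them brings its own heavy tiles into the same cell. Unless these tiles are very sparse, the cell becomes too heavy; and they can be sparse only if the earlier concentration was large.

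\begin{lm}\label{gapC}
If $0\le i<j<l\le k$ and $c_j-c_l\le c_i-c_j$, then
\[
\nu(j,l)\le(1-\ka)\,\nu(i,j)+p+1.
\]
\end{lm}

\begin{proof}
Put $q=j+p+1$. We may assume that $l>q$, since otherwise $\nu(j,l)\le p+1$. Put $N=n_{q+1}\cdots n_l$.

Take $u\in\TT_l$. By \eqref{count}, it has $\gea N$ ancestors in $\TT_q$ with $13\cdot2^{-c_q}$-separated directions. For each of them choose an ancestor in $\TT_j$. We get tiles $t_1,t_2,\dots$ with $2^{-c_q}$-separated directions, all within $6\cdot2^{-c_l}$ of $\al_u$. Since $4^{c_j}2^{-c_l}\le2^{c_i}$, (G) shows that all the cells $W_i(t_r)$ lie in $P=CD^2W_i(t_1)$. Let $\FF$ consist of the thin tiles of these cells. Then
\begin{equation}\label{total}
\sum_{t\in\FF}|t|\gea\pi_{ij}N|P|.
\end{equation}

We show that $\FF$ is essentially disjoint. Let $\Delta$ be the supremum of $|P'|^{-1}\sum_{t\in\FF,\,t\subset P'}|t|$ over the planks $P'$ which have the slope of some tile of $\FF$ and the same projection to the $y$-axis as $P$. Clearly $\Delta\gea1$. Fix $t\in\FF$ and a dyadic $\phi\ge2^{-c_j}$. The tiles $t'\in\FF$ meeting $t$ with $|\al_{t'}-\al_t|\sim\phi$ lie in such a plank of width $C\phi4^{c_j}$. So there are $\lea\Delta\phi2^{c_j}$ of them, and each has $|t\cap t'|\lesssim|t|/(\phi2^{c_j})$. Hence
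\begin{equation}\label{cordoba}
\sum_{t'\in\FF}|t\cap t'|\lea\Delta|t|\qquad(t\in\FF).
\end{equation}
Choose $P'$ giving at least $\Delta/2$. Suppose that its width is at least $2^{c_{j-1}}$. Then Lemma \ref{heavy}, applied to the tiles inside $P'$, produces $t\in\FF$ with $\av{w}{W_{j-1}(t)}\gea\la^j$. This is impossible for a thin tile. So the width is less than $2^{c_{j-1}}$. By Lemma \ref{gapB}, the slopes of the tiles inside $P'$ then differ by $\lesssim2^{c_{j-1}}4^{-c_j}\le2^{-c_q}$. These tiles therefore have only $O(1)$ directions, and $\Delta\lesssim1$.

Now \eqref{total}, \eqref{cordoba}, Lemma \ref{heavy} and \eqref{doubling} give
\begin{equation}\label{filled}
h_{ij}\gea\pi_{ij}N\la^j.
\end{equation}

On the other hand, all tiles of $\TT_j$ are thin. So $\pi_{ij}>0$ and $m_j\lesssim g_j\pi_{ij}\sum_W|W|$, the sum being over the cells that appear in $\Sigma_{ij}$. By \eqref{count}, for each of these cells
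\[
g_j=K_{i+1}\cdots K_j\,n_{i+1}\cdots n_j\,g_i\lea K_{i+1}\cdots K_j\,g_i\,\#\mathcal R(W).
\]
Together with \eqref{sigma} and \eqref{filled}, this yields
\[
m_j\lea K_{i+1}\cdots K_j\,\pi_{ij}\Sigma_{ij}\lea\frac{K_{i+1}\cdots K_j}{N}\,m_i\la^{i-j}.
\]
We have $N\gea K_{q+1}\cdots K_l$. Comparing with \eqref{mass}, we obtain $\nu(q,l)\le\nu(i,j)-\ka(j-i)$. Finally, $\nu(j,q)\le p+1$ and $j-i\ge\nu(i,j)$.
\end{proof}

\section{The end of the proof of Theorem \ref{tiles}}\label{end}

Let $\theta=1-\ka/2$ and fix an integer $A\ge3p/\ka^2$. Put
\[
\mu_r=\mu\quad(1\le r\le A),\qquad\mu_r=\mu\,\theta^{\,r-A}\quad(A<r\le2A),
\]
where $\mu$ is so large that $\ka\mu_r/2>p+2$ for all $r$. Take $k>2A(\mu+1)/\ka$. Since $\ka\le\nu_j\le1$, there are indices $0=i_0<i_1<\dots<i_{2A}<k$ with
\[
\mu_r\le\nu(i_{r-1},i_r)\le\mu_r+1.
\]
For $1\le r<2A$ we have
\[
\nu(i_r,i_{r+1})\ge\theta\mu_r>(1-\ka)(\mu_r+1)+p+1.
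\]
By Lemma \ref{gapC}, the differences $c_{i_{r-1}}-c_{i_r}$ strictly increase with $r$. Put $j=i_A$ and $m=i_{2A}-i_A$. Comparing the last $A$ differences with the first $A$, we get
\[
c_j-c_{j+m}>c_0-c_j.
\]
But $m\le\ka^{-1}\sum_{r>A}\frac32\mu_r\le3\mu/\ka^2$, while $j\ge A\mu\ge pm$. So Lemma \ref{gapA} applies and gives
\[
c_j-c_{j+m}<c_{j-pm}-c_j\le c_0-c_j.
\]
This contradiction proves Theorem \ref{tiles}.\qed

\section{The proof of Theorem \ref{sets}. From tiles to sets}\label{setsproof}

Put $R=1/\delta$, $Q=[w]_R$, $L=\log_2\max(R,\La)$, and $v=\min(\max(w,1),\La)$. Each of the two truncations increases the characteristic by at most $1$, so $[v]_R\le3Q$. Choose $c\ge1$ with $4^{-c-1}<2\delta\le4^{-c}$. In this section $\mathcal K$ denotes any quantity which, for every $\e>0$, is at most $C_\e(QL)^{C_\e}\La^\e$.

We first show that for every vector $a$ on tiles of level $c$
\begin{equation}\label{synth}
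\|\Phi_c^*a\|_{L^2(v)}^2\le\mathcal K\sum_T|a(T)|^2\av{v}{T}.
\end{equation}
By \eqref{semigroup}, \eqref{decay} and \eqref{doubling}, the left side is $\lesssim Q\sum_t|(U_{0,c}a)(t)|^2\av{v}{t}$, where $t$ has level $0$. At both levels split the tiles into $O(\log\La)$ classes, the $i$-th class having averages in $(2^{i-1},2^i]$. The block of $U_{0,c}$ from class $i$ to class $j$ has squared norm at most $\mathcal K2^{i-j}$. For $j\le i+1$ this holds because $U_{0,c}$ is a contraction. For $j>i+1$ it is Theorem \ref{tiles} applied to $2^{-i}v$. Summing the blocks proves \eqref{synth}.

The same inequality holds for the weight $\La/v$. Its dual form, combined with \eqref{doubling}, is
\begin{equation}\label{anal}
\sum_T|\langle f,\f_T\rangle|^2\av{v}{T}\le\mathcal K\|f\|_{L^2(v)}^2.
\end{equation}

A smooth angular partition of unity splits $B_\delta$ into four operators. After a rotation, each of them, say $B$, has its symbol supported in $\{|\xi|\le3/4,\ |\eta-\gamma(\xi)|\le2\delta\}$. The symbol of $\Phi_c^*\Phi_c$ equals $1$ there, so
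\[
B=\Phi_c^*\,(\Phi_cB\Phi_c^*)\,\Phi_c.
\]
In the coordinates adapted to any of our frequency parallelograms, the symbol of $B$ has bounded $C^{20}$ norm. Hence $\langle B\f_{T'},\f_T\rangle$ vanishes unless $|\al_T-\al_{T'}|\le2\cdot2^{-c}$. In that case it is $O(d^{-20})$, where $d\ge1$ is the least number with $T\subset dT'$. Also $\av{v}{T}\lesssim Qd^4\av{v}{T'}$ by \eqref{doubling}. By Schur's test, the middle factor has norm $\lesssim Q^{1/2}$ on $\ell^2$ with the weights $\av{v}{T}$.

With \eqref{synth} and \eqref{anal} we get $\|B_\delta\|_{L^2(v)\to L^2(v)}\le\mathcal K$. Since $v=\La$ on $E$ and $v=1$ on $F$, it follows that $\|\one_EB_\delta\one_F\|\le\mathcal K\La^{-1/2}$. Finally $L\lesssim\log\frac1\delta\cdot\log\La$, and the powers of $\log\La$ are absorbed by $\La^\e$.\qed

\section{The proofs of Theorems \ref{one} and \ref{stein}. Level sets and iteration}\label{mainproofs}

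We use one consequence of Schur's test and of the bound $\|B_\delta\|_{L^2\to L^2}\le1$. Let $(E_j)_{j\in\mathbb Z}$ and $(F_i)_{i\in\mathbb Z}$ be two families of disjoint sets. Suppose that for some $M\ge1$ and $\vartheta>1/2$
\begin{equation}\label{schur}
\|\one_{E_j}B_\delta\one_{F_i}\|\le M2^{-\vartheta(j-i)}\qquad(j\ge i+2).
\end{equation}
Then for $f$ supported in $\bigcup F_i$
\[
\sum_j2^j\|\one_{E_j}B_\delta f\|_2^2\le C_\vartheta M^2\sum_i2^i\|\one_{F_i}f\|_2^2.
\]
In both proofs $E_j=\{2^j\le w<2^{j+1}\}$.

\begin{proof}[Proof of Theorem \ref{one}]
Given a rectangle, make it an axis-parallel square by a rotation and a stretch along one axis. The transformed weight has classical $A_2$ constant at most $[w]_\infty$. The reverse H\"older inequality \cite{CoF}, applied to $w$ and to $w^{-1}$, therefore gives $s>1$ with $[w^s]_\infty\le C$. Here $s$ and $C$ depend only on $[w]_\infty$.

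Take $F_i=E_i$, and apply Theorem \ref{sets} to the weight $(2^{-i-1}w)^s$ with $\La=2^{s(j-i-1)}$. Choose $\e$ with $s(\frac12-\e)>\frac12$. We get \eqref{schur} with $M=C(\log\frac1\delta)^A$, which proves the first assertion.

For the second, let $n=\lfloor R^2\rfloor$. Let $G$ be a smooth function equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. On $\mathbb Z^2$ the symbol of $S_R$ coincides with $G(|\zeta|^2-n)$. A dilation, which does not change $[w]_\infty$, turns this into $G(n(|\zeta|^2-1))$. Telescoping over $\delta=2^r/n$ writes it as a sum of $O(\log R)$ bounded multiples of symbols of the type $B_\delta$, plus a symbol from a bounded subset of $C_c^\infty$. The last one is bounded on $L^2(w)$ because $w\in A_2$.

So $G(|\zeta|^2-n)$ has norm at most $C(\log R)^{A+1}$ on $L^2(\R^2,w)$, and its kernel is a Schwartz function. Apply it to $f\one_{[-m,m]^2}$, where $f$ is a trigonometric polynomial. Divide the squared norms by $4m^2$ and let $m\to\infty$.
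\end{proof}

\begin{proof}[Proof of Theorem \ref{stein}]
Choose $\e$ with $s(\frac12-2\e)>\frac12$, and then an integer $k\ge C_\e/\e$. Write $N=N_{1/\delta}$ and
\[
V=\bigl(N^k(w^s)\bigr)^{1/s},\qquad F_i=\{2^i\le V<2^{i+1}\}.
\]
We may assume that $w^s$ is locally integrable and not almost everywhere zero, so that $V>0$, and that $f$ vanishes where $V=\infty$.

Fix $j\ge i+2$ and put $\La=2^{s(j-i-1)}$. On $F_i$ we have $N^k\one_{E_j}\le1/\La$. We use a finite section of the Rubio de Francia algorithm \cite{RdF}:
\[
v=1+\sum_{r=0}^{k-1}\La^{1-r/k}N^r\one_{E_j}.
\]
Clearly $v\ge\La$ on $E_j$. The iterates $N^r\one_{E_j}$ increase with $r$ almost everywhere, so $v\le k+1$ on $F_i$. Since $N^k\one_{E_j}\le1$, we have $Nv\le2\La^{1/k}v$. Hence $[v]_{1/\delta}\le2\La^{1/k}$.

Apply Theorem \ref{sets} to $v/(k+1)$, or use the trivial bound if $\La<2(k+1)$. We get
\[
\|\one_{E_j}B_\delta\one_{F_i}\|\le C\Bigl(\log\frac1\delta\Bigr)^{C_\e}\La^{-\frac12+2\e}.
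\]
This is \eqref{schur}, and the theorem follows.
\end{proof}

\section{Discussion}

We have not decided whether the disc multiplier itself is bounded on $L^2(w)$ for every $w$ with $[w]_\infty<\infty$. The logarithms enter when we select the levels $c_j$, when we pigeonhole, when we discard the tails of packets, and when we sum over dyadic angles. The argument by contradiction also gives no explicit values of $A$ and $k$.

The proof is two-dimensional in two places: Lemma \ref{biorth}, and the $L^2$ estimates for intersecting tiles in Lemmas \ref{gapA} and \ref{gapC}. We make no claim in higher dimensions.

\end{document}
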